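\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\bf Domain Walls in Coupled Gross--Pitaevskii Systems\\ Move as Vortex Sheets with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
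\maketitle

\begin{abstract}
Two immiscible condensates are separated by a domain wall, which is known to be orbitally stable in one dimension. We determine the motion of curved domain walls in every dimension $d\ge2$ and for every coupling $\gamma>1$. Every smooth potential flow of two incompressible fluids of equal density with surface tension on the torus is the sharp interface limit of solutions to the coupled Gross--Pitaevskii system, for as long as the flow is smooth. These solutions have expansions to any order in the thickness of the wall, and they are stable under perturbations that are small as a power of the thickness. The main difficulty is that the two condensates slip past each other inside the wall. We overcome it with a coercive energy for the linearized flow whose growth rate does not depend on the thickness.
\end{abstract}

\section{Introduction}

A {\em domain wall} is the thin layer in which one of two mutually repelling condensates gives way to the other. Such a wall is expected to behave like the interface between two classical liquids. It has a surface tension \cite{Barankov,VS}, it carries capillary waves \cite{Mazets,TK}, and it develops the Rayleigh--Taylor and Kelvin--Helmholtz instabilities \cite{Sasaki,Takeuchi,Kobyakov}. The physics literature explains these effects by passing from the wave equations for the condensates to two-fluid hydrodynamics with a sharp interface. Here we justify that passage.

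The model is the coupled Gross--Pitaevskii (GP) system
\begin{equation}\label{GP}
i\partial_t\Psi_j=-\Delta\Psi_j+(|\Psi_j|^2+\gamma|\Psi_k|^2)\Psi_j ,\qquad \gamma>1 .
\end{equation}
Throughout, $j\in\{1,2\}$ and $k=3-j$. A flat wall is a solution $e^{-it}U(x_1)$, where $U=(U_1,U_2)$ satisfies
\begin{equation}\label{ODE}
-U_j''+(U_j^2+\gamma U_k^2-1)U_j=0,\qquad U(-\infty)=(0,1),\quad U(+\infty)=(1,0).
\end{equation}
The linearization of \eqref{ODE} is the operator
\[
L=-\partial_z^2+M(U),\qquad
M(a)=\begin{bmatrix}3a_1^2+\gamma a_2^2-1&2\gamma a_1a_2\\ 2\gamma a_1a_2&\gamma a_1^2+3a_2^2-1\end{bmatrix}.
\]
By Theorems 2.1, 2.4 and 3.1 in \cite{ABCP} (see also Sections 1 and 2 in \cite{CPP}), there is a solution of \eqref{ODE} with the following properties.
\begin{itemize}
\item[(a)] $U_1(z)=U_2(-z)>0$ and $U_1'>0$. The function $U$ tends to its limits exponentially fast, together with all derivatives.
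\item[(b)] $C^{-1}e^{\sqrt{\gamma-1}\,z}\le U_1(z)\le Ce^{\sqrt{\gamma-1}\,z}$ for $z\le0$.
\item[(c)] $LU'=0$, and $(Lg,g)_{L^2}\ge c\|g\|_{H^1}^2$ for some $c>0$ and all $g\in H^1(\R;\R^2)$ with $(g,U')_{L^2}=0$.
\end{itemize}
The energy of the wall per unit area is
\[
\sigma:=2\int_\R|U'|^2\,dz .
\]
Contreras, Pelinovsky and Plum sharpened the stability result of \cite{ABCP} as follows.

\begin{Theorem}[\cite{CPP}]\label{old}
Let $d=1$ and let $R_0$ be large. Measure the distance from $\Psi$ to $U$ by
\[
\Big(\sum_j\int_\R\big(|\Psi_j'-U_j'|^2+(\gamma-1)(1-U_j^2)|\Psi_j-U_j|^2\big)dx\Big)^{1/2}
+\sum_j\big\||\Psi_j|^2-U_j^2\big\|_{L^2(|x|\ge R_0)} .
\]
Among bounded solutions of \eqref{GP} with finite energy, $U$ is stable in this distance, modulo translations and the two phase rotations.
\end{Theorem}

In higher dimensions a wall can bend, and the two condensates can flow along it with different velocities. The static problem is well understood: the energy $\Gamma$-converges to a perimeter \cite{AR,GR,GM}. To describe the dynamics, consider a wall whose size is $\e^{-1}$ times its thickness. Capillary waves have frequency of order $\e^{3/2}$ at this scale, so we put $\Psi(t,x)=e^{-it}\psi(\e^{3/2}t,\e x)$. We also allow smooth real external potentials $G_j(t,x)$, and we obtain
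\begin{equation}\label{GPe}
i\sqrt\e\,\partial_t\psi_j=-\e\Delta\psi_j+\e^{-1}(|\psi_j|^2+\gamma|\psi_k|^2-1)\psi_j+G_j\psi_j,
\qquad x\in\T^d=\R^d/(2\pi\Z)^d .
\end{equation}
The case $G_j=0$ is exactly \eqref{GP}.

In the conjectured limit, a closed embedded hypersurface $\Gamma_t\ne\emptyset$ separates $\T^d$ into two open sets $\Omega_1(t)$ and $\Omega_2(t)$, which need not be connected. Let $r$ be the signed distance to $\Gamma_t$, positive in $\Omega_1$. The fluid in $\Omega_j$ has velocity $2\nabla\Phi_j$ and pressure $-q_j$, where $q_j:=\partial_t\Phi_j+|\nabla\Phi_j|^2+G_j$, and
\begin{equation}\label{VS}
\left\{\begin{array}{ll}
\Delta\Phi_j=0&\text{in }\Omega_j(t),\\
\partial_tr+2\nabla\Phi_j\cdot\nabla r=0&\text{on }\Gamma_t,\quad j=1,2,\\
q_1-q_2=\sigma\Delta r&\text{on }\Gamma_t .
\end{array}\right.
\end{equation}
These are the incompressible Euler equations for two irrotational fluids with surface tension $\sigma$. The tangential velocity jumps across $\Gamma_t$, so $\Gamma_t$ is a vortex sheet. Local well-posedness is proved, in several geometric settings, in \cite{Ambrose,AM,CCS,SZ}. We take a smooth solution as given.

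Sharp interface limits are classical for dissipative equations \cite{dMS,Chen,ABC}, and they are known for viscous two-phase flows \cite{HL,AFLM}, where the velocity is continuous. Among conservative problems, interfaces of scalar wave equations are treated in \cite{Jerrard} and vortex filaments of the scalar GP equation in \cite{dPJMW}. Analytic vortex sheets without surface tension are obtained as limits of Euler flows in \cite{EFM}. We know of no earlier rigorous derivation of \eqref{VS} from \eqref{GPe}.

We allow each $\Phi_j$ to be the sum of a periodic function and a linear function $\mathbf m_j\cdot x$ with constant $\mathbf m_j$, so that counterflows along a flat wall are included. We call $\e$ {\em admissible} if $\mathbf m_j/\sqrt\e\in\Z^d$ for $j=1,2$. If $\mathbf m_1=\mathbf m_2=0$, every $\e$ is admissible. We fix smooth extensions of the $\Phi_j$ to the whole torus. Adding one function of $t$ to both potentials does not affect \eqref{VS}, and we use this freedom to impose
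\begin{equation}\label{normal}
\sum_j\int_{\Omega_j(t)}q_j\,dx=|\Gamma_t|\int_\R(|U|^2-1)\,dz .
\end{equation}
Our main result is the following.

\begin{Theorem}\label{main}
Let $\gamma>1$, $d\ge2$, and let $s>d/2+1$ be an integer. There is $K_0=K_0(d,s)$ with the following property. Let $(\Gamma_t,\Phi_1,\Phi_2)$ be a smooth solution of \eqref{VS} and \eqref{normal} on $[0,T]$, and let $K\ge2K_0$ be an integer. For all small admissible $\e$ there are smooth functions $\psi^{\app}$, given by the expansion \eqref{ansatz}, and hypersurfaces $\Gamma^\e_t$, which are $O(\e)$-close to $\Gamma_t$ in every $C^l$ norm, such that if
\begin{equation}\label{data}
\|\psi_0-\psi^{\app}(0)\|_{H^s}\le\e^K,
\end{equation}
then the solution of \eqref{GPe} with $\psi(0)=\psi_0$ exists on $[0,T]$ and
\begin{equation}\label{close}
\sup_{t\in[0,T]}\|\psi(t)-\psi^{\app}(t)\|_{H^s}\le\e^{K-K_0}.
\end{equation}
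Moreover, let $r^\e$ be the signed distance to $\Gamma^\e_t$. Then, on $[0,T]\times\T^d$,
\begin{gather}
\big|\psi_j-U_j(r^\e/\e)\,e^{i\Phi_j/\sqrt\e}\big|\le C\sqrt\e,\label{conv1}\\
\big||\psi_j|-U_j(r^\e/\e)\big|+\big|\sqrt\e\operatorname{Im}(\bar\psi_j\nabla\psi_j)-U_j^2(r^\e/\e)\nabla\Phi_j\big|\le C\e,\label{conv2}
\end{gather}
with $C$ independent of $\e$. In particular, the densities $|\psi_j|^2$ and the currents $2\sqrt\e\operatorname{Im}(\bar\psi_j\nabla\psi_j)$ converge to $\one_{\Omega_j}$ and $2\one_{\Omega_j}\nabla\Phi_j$ in $L^\infty_tL^1_x$, at the rate $\e$.
\end{Theorem}

\begin{remark}
No smallness, symmetry or analyticity of the limiting flow is assumed, and $[0,T]$ is any interval on which it is smooth. In the variables of \eqref{GP}, a wall of size $\e^{-1}$ is followed for a time $T\e^{-3/2}$. For a flat wall with velocity jump $W$ and $G_j=0$, the system \eqref{VS} has the dispersion relation $\omega^2=\sigma|\mathbf k|^3-\frac14(W\cdot\mathbf k)^2$ in the frame of the mean flow. Thus the theorem covers both capillary waves and the nonlinear stage of the Kelvin--Helmholtz instability. Potentials $G_1\ne G_2$ give Rayleigh--Taylor flows.
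\end{remark}

\begin{remark}
The data in \eqref{data} form an open set, but they are well prepared. We do not treat data that carry sound waves of larger amplitude, circulation around loops that are contractible in $\T^d$, or changes in the topology of $\Gamma_t$.
\end{remark}

\begin{remark}
The plan of combining an expansion of high order with a spectral estimate comes from \cite{dMS,Chen,ABC}, and Lemma \ref{Lplus} is a vector version of their estimate. The use of a linearized energy for semiclassical Schr\"odinger equations with layers goes back to \cite{CR}. As in \cite{CPP}, real and imaginary parts are measured in different weighted norms. The new issue is the slip between the components. We transport both of them with a single vector field that preserves the normal coordinates of the wall. The linearized system is then Hamiltonian, and its energy changes slowly. The price is a term in the energy that appears to be too large by a factor $\e^{-1/2}$. Lemma \ref{slip} shows that it is in fact of lower order than the surface tension.
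\end{remark}

Section 2 describes the approximate solutions and introduces the energy of a perturbation. Section 3 shows that this energy is coercive, and Section 4 bounds its growth uniformly in $\e$. Section 5 passes to higher Sobolev norms, and Section 6 completes the proof of Theorem \ref{main}. The approximate solutions are constructed in Appendix A.

\section{Decomposition of the energy}

From now on $\e$ is small, and the constants $c,C,m$ do not depend on $\e$ or $t$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the real inner product of $L^2$, and $\langle z\rangle=1+|z|$. A quantity is $O(\e^\infty)$ if it is $O(\e^n)$ for every $n$.

Let $\nu$ be the unit normal of $\Gamma_t$ that points into $\Omega_1$. Let $\bx(t,\cdot):\Sigma\to\Gamma_t$ be a smooth family of parametrizations with $\partial_t\bx$ parallel to $\nu$. The hypersurface $\Gamma_t^\e$ is parametrized by $\bx^\e=\bx+\xi\nu$, where $\xi(\e,t,y)$ is a polynomial in $\e$ with smooth coefficients that vanishes at $\e=0$. Its normal is $\nu^\e$, and its two sides are $\Omega_j^\e$. We now write $r$ for $r^\e$ and put $z=r/\e$. For a small fixed $\delta$, the formula
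\[
x=\bx^\e(t,y)+r\nu^\e(t,y)
\]
defines coordinates $(r,y)$ on $\{|r|<2\delta\}$, which are smooth in $(\e,t,x)$ up to $\e=0$. We have $dx=J\,dr\,dS$, where $dS$ is the area element of $\Gamma^\e_t$, and $\nabla=\nabla r\,\partial_r+\nabla_\tau$.

In the tube $\cU=\{|r|<\delta\}$ let $X=\partial_t\bx^\e+r\partial_t\nu^\e$. Extend $X$ to $\T^d$ with a fixed cutoff, and put
\[
D=\partial_t+X\cdot\nabla,\qquad S=\nabla X+(\nabla X)^T .
\]
In $\cU$, the operator $D$ is the time derivative at fixed $(r,y)$, and $S$ is the time derivative of the Euclidean metric written in these coordinates. That metric is $dr^2$ plus a metric in $y$. Hence
\begin{equation}\label{frame}
Dr=0,\qquad S\nabla r=0\qquad\text{in }\cU .
\end{equation}

For real functions $a_j,\vp_j$, let $\psi_j^{\app}=a_je^{i\vp_j/\sqrt\e}$ and
\begin{gather*}
V_j=2\nabla\vp_j,\qquad T_j=\partial_t+V_j\cdot\nabla+\tfrac12\dv V_j,\\
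q_j^{\app}=\partial_t\vp_j+|\nabla\vp_j|^2+G_j,\qquad P_j=a_j^2+\gamma a_k^2-1+\e q_j^{\app}.
\end{gather*}
The error made by $\psi^{\app}$ in \eqref{GPe} is $e^{i\vp_j/\sqrt\e}(i\sqrt\e\,\mathcal C_j-\e^{-1}\mathcal B_j)$, where
\[
\mathcal B_j=(-\e^2\Delta+P_j)a_j,\qquad \mathcal C_j=T_ja_j .
\]

Let $\cP_j$ be the class of smooth functions of $(z,t,y)$ all of whose derivatives grow at most polynomially in $z$, and decay exponentially at the end of the $z$-axis where $U_j\to1$. Fix a smooth cutoff $0\le\chi\le1$ with $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$, and let $R=|\log\e|^2$. For any integers $K'\ge7$ and $s'\ge1$, Theorem A in the appendix provides $\xi$, $a_j$ and $\vp_j$ with the following properties.
\begin{enumerate}
\item[(i)] The amplitudes and phases are
\begin{equation}\label{ansatz}
a_j=\chi(z/R)A_jU_j(z)e^{\e p_j}+\big(1-\chi(z/R)\big)A_j\one_{\Omega_j^\e},\qquad
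\vp_j=\Phi_j^\e+\e^2\chi(z/R)\theta_j .
\end{equation}
Here $A_j=1-\frac\e2q_j+O(\e^2)$ and $\Phi_j^\e-\Phi_j=O(\e)$ are polynomials in $\e$ with smooth coefficients on $[0,T]\times\T^d$, and $p_j,\theta_j$ are polynomials in $\e$ with coefficients in $\cP_j$.
\item[(ii)] Let $q_j$ and the curvature $H=\Delta r^0$ be evaluated at $\bx(t,y)\in\Gamma_t$. The first corrector $a^1_j=U_j(p_j|_{\e=0}-\frac12q_j)$ satisfies
\begin{equation}\label{a1}
La^1=HU'-\diag(q_1,q_2)U .
\end{equation}
\item[(iii)] $\|\mathcal B_j\|_{C^{s'}}+\|\mathcal C_j\|_{C^{s'}}\le\e^{K'}$ on $[0,T]\times\T^d$.
\end{enumerate}
By (b), $a^1$ is bounded with all its derivatives.

We shall divide by the amplitudes, so we raise them slightly. Put
\[
u_j=a_j+\e^6,\qquad \mu_j=\frac{\e^6}{u_j}\in(0,1],\qquad \kappa_j=\frac{Du_j}{u_j},
\]
and
\begin{equation}\label{Ye}
Y_j=\frac{(-\e^2\Delta+P_j)u_j}{u_j}=\mu_j(P_j+\e^{-6}\mathcal B_j),\qquad
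e_j=\frac{T_ju_j}{u_j}=\mu_j\big(\tfrac12\dv V_j+\e^{-6}\mathcal C_j\big).
\end{equation}
Let $\cV=M(a)+\e\diag(q_1^{\app},q_2^{\app})$, and let $\omega=\min\{\e^2\langle z\rangle^m,\e\}$ with $m\ge2$ large.

\begin{Lemma}\label{bounds}
We have $a_j=U_j(z)+O(\e)$ on $\T^d$, and $V_j=2\nabla\Phi_j^\e+\tilde V_j$. Furthermore,
\begin{gather}
|\tilde V_j|+|D\tilde V_j|\le\e^{3/4},\qquad \kappa_j^2+\e^2|\nabla\kappa_j|^2\le C\omega,\label{b1}\\
|\partial_ru_j-\e^{-1}U_j'(z)|+|\nabla_\tau u_j|\le C\quad\text{in }\cU,\label{b2}\\
Y_j\ge c\mu_j-C\e^6,\qquad |Y_j|+|DY_j|\le C\mu_j,\qquad |e_j|+|De_j|\le C\e^{-1/4}\mu_j.\label{b3}
\end{gather}
Where $|r|\ge\delta/2$, we have $c\le\cV\le C$ and $|D\cV|\le C\e$. In $\cU$,
\begin{equation}\label{b4}
\cV=M(U)+\e\cV_1(z,t,y)+\cV_2,\qquad|\cV_1|+|\partial_t\cV_1|\le C,\qquad|\cV_2|+|D\cV_2|\le C\omega,
\end{equation}
and
\begin{equation}\label{cancel}
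\int_\R\cV_1U'\cdot U'\,dz=0\qquad\text{for all }(t,y).
\end{equation}
\end{Lemma}

\begin{proof}
For $|z|\ge2R$ we have $a_j=A_j\one_{\Omega_j^\e}$ and $\vp_j=\Phi_j^\e$. For $R\le|z|\le2R$, the first identity holds up to $O(\e^\infty)$, with all derivatives, by (a). Such errors may be divided by $u_j\ge\e^6$. For $|z|\le2R$, every fixed power of $\langle z\rangle$ is at most $\e^{-1/8}$. The operators $D$ and $\nabla_\tau$ do not act on $z$, while $\partial_t$ and $\partial_r$ cost a factor $\e^{-1}$. Therefore
\[
\tilde V_j=O(\e\langle z\rangle^m),\qquad \dv\tilde V_j=O(\langle z\rangle^m)\qquad\text{for }|z|\le2R,
\]
and Taylor's formula gives, in $\cU$,
\[
a_j=U_j+\e a_j^1+O(\omega),\qquad \e q_j^{\app}=\e q_j(t,\bx(t,y))+O(\omega).
\]
All these bounds persist after applying $D$, $\nabla_\tau$ or $\e\partial_r$. For $|z|\le R$ we also have
\[
\kappa_j=\frac{a_j}{u_j}\big(D\log A_j+\e Dp_j\big),\qquad \e\Big|\nabla\frac{a_j}{u_j}\Big|\le\e|\nabla\log a_j|\le C,
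\]
because $U_j'/U_j$ is bounded by (b) and \eqref{ODE}. This proves \eqref{b1}, \eqref{b2} and \eqref{b4}, with $\cV_1=M'(U)[a^1]+\diag(q_1,q_2)$. The bounds for $|r|\ge\delta/2$ hold because $M(1,0)$ and $M(0,1)$ are positive definite.

If $a_j$ is smaller than a suitable constant, then $a_k$ is close to $1$ and $P_j\ge(\gamma-1)/2$. Elsewhere $\mu_j\le C\e^6$. So \eqref{b3} follows from \eqref{Ye}, (iii) and $D\mu_j=-\kappa_j\mu_j$.

Finally, $M$ is the Hessian of a function, so $M'(U)[U']a^1=M'(U)[a^1]U'$. Differentiating \eqref{a1} in $z$ gives $L\partial_za^1+\cV_1U'=HU''$. The inner product with $U'$ yields \eqref{cancel}.
\end{proof}

Let $\eta$ solve the linearization of \eqref{GPe} at $\psi^{\app}$, and write
\[
\eta_j=e^{i\vp_j/\sqrt\e}\big(v_j+i\e^{-1/2}w_j\big)
\]
with real $v,w$. Then
\begin{equation}\label{lin}
T_jv_j=\e^{-2}(L_-w)_j,\qquad T_jw_j=-\e^{-1}(L_+v)_j,
\end{equation}
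where $L_+=-\e^2\Delta+\cV$ and $L_-=-\e^2\Delta+\diag(P_1,P_2)$. We introduce the perturbations of density and phase, and the velocity relative to the frame:
\[
n_j=u_jv_j,\qquad b_j=w_j/u_j,\qquad Z_j=V_j-X .
\]
The energy of the perturbation is
\begin{equation}\label{Q}
Q=\e^{-1}(L_+v,v)+\sum_j\int\Big(u_j^2|\nabla b_j|^2+\e^{-2}Y_jw_j^2+2n_jZ_j\cdot\nabla b_j+2e_jn_jb_j\Big)dx .
\end{equation}

\begin{Lemma}\label{Ham}
Regard $Q$ as a time-dependent quadratic form in $(n,b)$. Then \eqref{lin} is equivalent to
\begin{equation}\label{hamilton}
Dn_j+n_j\dv X=\frac12\frac{\delta Q}{\delta b_j},\qquad Db_j=-\frac12\frac{\delta Q}{\delta n_j}.
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{Ye}, we have $u_j(L_-w)_j=-\e^2\dv(u_j^2\nabla b_j)+Y_ju_jw_j$ and
\[
u_jT_jv_j=\partial_tn_j+\dv(n_jV_j)-e_jn_j,\qquad T_jw_j=u_j(\partial_tb_j+V_j\cdot\nabla b_j+e_jb_j).
\]
So \eqref{lin} becomes
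\begin{align}
\partial_tn_j+\dv(n_jV_j)&=-\dv(u_j^2\nabla b_j)+\e^{-2}Y_ju_jw_j+e_jn_j,\label{neq}\\
\partial_tb_j+V_j\cdot\nabla b_j&=-\e^{-1}u_j^{-1}(L_+v)_j-e_jb_j.\nonumber
\end{align}
Substituting $V_j=X+Z_j$ gives \eqref{hamilton}.
\end{proof}

We call a vector field {\em almost tangent} if it can be written as $Z^{(1)}+Z^{(2)}$ with
\[
\|Z^{(1)}\|_{C^1(\T^d)}\le C,\qquad Z^{(1)}\cdot\nabla r=0\ \text{ on }\Gamma^\e_t,\qquad|Z^{(2)}|\le C\e^{3/4}.
\]

\begin{Lemma}\label{tangent}
The fields $Z_j$ and $\dot Z_j:=DZ_j-(Z_j\cdot\nabla)X$ are almost tangent.
\end{Lemma}

\begin{proof}
By \eqref{frame}, the normal component of $2\nabla\Phi_j^\e-X$ on $\Gamma_t^\e$ is
\begin{equation}\label{alpha0}
\alpha_j^\circ:=(\partial_tr+2\partial_r\Phi_j^\e)\big|_{\Gamma_t^\e}.
\end{equation}
This function is smooth in $(\e,t,y)$, and it vanishes at $\e=0$ by \eqref{VS}. Take
\[
Z^{(2)}=\tilde V_j+\chi(4r/\delta)\alpha_j^\circ\nabla r,\qquad Z^{(1)}=Z_j-Z^{(2)} .
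\]
The field $Z^{(1)}$ is smooth in $(\e,t,x)$ and tangent to $\Gamma^\e_t$. Since $Dr=0$, we have $\dot Z^{(1)}\cdot\nabla r=D(Z^{(1)}\cdot\nabla r)$, which vanishes at $r=0$. Both $Z^{(2)}$ and $\dot Z^{(2)}$ are $O(\e^{3/4})$ by \eqref{b1}.
\end{proof}

\section{Coercivity in a weighted $H^1$ space}

In this section $t$ is fixed and $\Gamma=\Gamma_t^\e$. Choose smooth functions with $\chi_0^2+\chi_1^2=1$, where $\chi_0=\chi_0(r)$ is supported in $\cU$ and equals $1$ for $|r|\le\delta/2$. Given $v$, extend $g=J^{1/2}\chi_0v$ by zero to $\R\times\Gamma$, which carries the measure $dr\,dS$. Split
\[
g=\e^{-1}f(y)U'(r/\e)+g^\perp,\qquad\int_\R g^\perp\cdot U'(r/\e)\,dr=0\quad\text{for all }y.
\]
The function $-f$ is the normal displacement of the wall. Let $\nabla_\Gamma$ be the gradient on $\Gamma$ at fixed $r$. By orthogonality,
\begin{equation}\label{pyth}
\e\|g\|^2=\tfrac\sigma2\|f\|^2+\e\|g^\perp\|^2,\qquad
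\e\|\nabla_\Gamma g\|^2=\tfrac\sigma2\|\nabla_\Gamma f\|^2+\e\|\nabla_\Gamma g^\perp\|^2 .
\end{equation}
We define
\begin{gather*}
\|v\|_*^2=\|f\|_{H^1(\Gamma)}^2+\e^{-1}\big(\|g^\perp\|^2+\|\chi_1v\|^2\big)
+\e\big(\|\partial_rg^\perp\|^2+\|\nabla_\Gamma g^\perp\|^2+\|\nabla(\chi_1v)\|^2\big),\\
\cN^2=\|v\|_*^2+\sum_j\Big(\|u_j\nabla b_j\|^2+\e^{-2}\int\mu_jw_j^2\,dx\Big)+\e^3\|w\|^2 .
\end{gather*}
The identity $v=\chi_0J^{-1/2}g+\chi_1^2v$ and the exponential decay of $U'$ and $U''$ give
\begin{gather}
\|v-\e^{-1}\chi_0J^{-1/2}fU'(z)\|\le C\e^{1/2}\|v\|_*,\label{e1}\\
\e\|v\|^2+\e\|\nabla_\tau v\|_{L^2(\cU)}^2+\e\|\nabla v\|^2_{L^2(\T^d\setminus\cU)}\le C\|v\|_*^2,\label{e2}\\
\e^2\|v\|^2+\int\omega\big(|v|^2+\e^2|\nabla v|^2\big)dx\le C\e\|f\|^2+C\e^2\|v\|_*^2.\label{e3}
\end{gather}
In \eqref{e3} we used $\omega\le\e^2\langle z\rangle^m$ for the part containing $f$, and $\omega\le\e$ for the rest.

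\begin{Lemma}\label{Lplus}
For all $v\in H^1(\T^d;\R^2)$,
\[
c\|v\|_*^2-C\|f\|^2\le\e^{-1}(L_+v,v)\le C\|v\|_*^2,\qquad \e^{-1}|((D\cV)v,v)|\le C\|v\|_*^2 .
\]
\end{Lemma}

\begin{proof}
We have
\[
(L_+v,v)=(L_+\chi_0v,\chi_0v)+(L_+\chi_1v,\chi_1v)+O(\e^2\|v\|^2).
\]
By Lemma \ref{bounds}, the second term is comparable to $\|\chi_1v\|^2+\e^2\|\nabla(\chi_1v)\|^2$. An integration by parts in $r$ shows that the first term equals
\[
\iint\big(\e^2|\partial_rg|^2+M(U)g\cdot g\big)+\e^2\|\nabla_\tau(\chi_0v)\|^2+\e\iint\cV_1g\cdot g+\iint\cV_2g\cdot g+O(\e^2\|v\|^2).
\]
By (c), the first integral is comparable to $\|g^\perp\|^2+\e^2\|\partial_rg^\perp\|^2$. The tangential term is comparable to $\e^2\|\nabla_\Gamma g\|^2$, up to $O(\e^2\|v\|^2)$, and \eqref{pyth} applies to it. In the integral with $\cV_1$, the part quadratic in $f$ vanishes by \eqref{cancel}. Hence
\[
\e\Big|\iint\cV_1g\cdot g\Big|\le C\e^{1/2}\|f\|\|g^\perp\|+C\e\|g^\perp\|^2\le C\e\|f\|\|v\|_*+C\e^2\|v\|_*^2 .
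\]
The remaining terms are bounded by \eqref{e3}. Dividing by $\e$ and using Young's inequality proves the first claim.

In $\cU$ we have $D\cV=\e\partial_t\cV_1+D\cV_2$, and $\partial_t\cV_1$ also satisfies \eqref{cancel}. So the same two bounds apply to $((D\cV)\chi_0v,\chi_0v)$. On the support of $\chi_1$ we use $|D\cV|\le C\e$.
\end{proof}

\begin{Lemma}\label{mult}
Let $h$ be a scalar function bounded in $C^2(\T^d)$, and let $\kappa=\diag(\kappa_1,\kappa_2)$. Then
\[
\Big|\int h\big(\e^2|\nabla v|^2+\cV v\cdot v\big)dx\Big|+|(L_+v,hv)|+|(L_+v,\kappa v)|\le C\e\|v\|_*^2 .
\]
\end{Lemma}

\begin{proof}
By Lemma \ref{Lplus} and \eqref{pyth}, $\tilde L:=L_++C_1\e^2\ge0$ for some $C_1$. Let $I(h)$ denote the integral in the statement. For $h\ge1$,
\[
I(h)=(L_+\sqrt h\,v,\sqrt h\,v)+O(\e^2\|v\|^2)\ge-C\e^2\|v\|^2 .
\]
Applying this to $\|h\|_\infty+1\pm h$ gives $|I(h)|\le C(L_+v,v)+C\e^2\|v\|^2\le C\e\|v\|_*^2$. Next, $(L_+v,hv)=I(h)-\frac{\e^2}2\int|v|^2\Delta h$. Finally, by \eqref{b1} and \eqref{e3},
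\[
(\tilde L\kappa v,\kappa v)\le C\int\omega\big(|v|^2+\e^2|\nabla v|^2\big)dx\le C\e\|v\|_*^2 ,
\]
and the Cauchy--Schwarz inequality for the form $\tilde L$ bounds the last term.
\end{proof}

A direct estimate of the slip term in \eqref{Q} gives only $C\e^{-1/2}\cN^2$. The next lemma removes this loss.

\begin{Lemma}\label{slip}
Let $Z$ be almost tangent and let $0<\lambda<\delta/4$. If $\e$ is small in terms of $\lambda$, then for all $v$ and $b$,
\[
\Big|\int u_jv_jZ\cdot\nabla b\,dx\Big|\le C\big(\lambda^{1/2}\|v\|_*+\lambda^{-1/2}\|f\|\big)\|u_j\nabla b\|,
\]
with $C$ independent of $\lambda$.
\end{Lemma}

\begin{proof}
By \eqref{e1}, \eqref{e2} and the decay of $U'$, we may replace $Z$ by $Z^{(1)}$ and $v_j$ by $\e^{-1}\chi(r/\lambda)J^{-1/2}fU_j'(z)$, at the cost of $C\e^{1/4}\|v\|_*\|u_j\nabla b\|$. The normal component of $Z^{(1)}$ is $O(|r|)$, and $\e^{-1}rU_j'(z)$ is bounded. So this component contributes at most $C\|f\|\|u_j\nabla b\|$. By \eqref{b2}, replacing $\e^{-1}U_j'$ by $\partial_ru_j$ has the same cost.

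What remains is $\frac12\iint\partial_r(u_j^2)\,F\cdot\nabla_\Gamma b\,dr\,dS$. Here $F(r,\cdot)$ is the vector field on $\Gamma$ obtained by multiplying the $y$-components of $Z^{(1)}$ by $\chi(r/\lambda)J^{1/2}f$. It satisfies
\[
\|F\|_{H^1(\R\times\Gamma)}\le C\big(\lambda^{1/2}\|f\|_{H^1}+\lambda^{-1/2}\|f\|\big).
\]
We integrate by parts in $r$ and then in $y$:
\[
\iint\partial_r(u_j^2)\,F\cdot\nabla_\Gamma b=\iint\Big(\dv_\Gamma(u_j^2F)\,\partial_rb-u_j^2\,\partial_rF\cdot\nabla_\Gamma b\Big).
\]
No normal derivative of $u_j$ is left, and $|\nabla_\Gamma(u_j^2)|\le Cu_j$ by \eqref{b2}. So the right-hand side is at most $C\|F\|_{H^1}\|u_j\nabla b\|$.
\end{proof}

The negative term $-C\|f\|^2$ in Lemma \ref{Lplus} reflects the long-wave instabilities of \eqref{VS}. We compensate for it with a weak norm of the density.

\begin{Lemma}\label{coercive}
If $C_2$ is large enough, then
\[
\mathcal E:=Q+\e^4\|v\|^2+\e^3\|w\|^2+C_2\|n_1\|_{H^{-1}}^2
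\]
satisfies $c\cN^2\le\mathcal E\le C\cN^2$.
\end{Lemma}

\begin{proof}
By \eqref{e1}, for $h\in H^1(\T^d)$,
\[
\int n_1h\,dx=\iint\e^{-1}\chi_0J^{1/2}u_1U_1'(z)\,fh\,dr\,dS+O(\e^{1/2}\|v\|_*\|h\|).
\]
The trace theorem on the level sets of $r$ gives $\|n_1\|_{H^{-1}}\le C\|v\|_*$. Now take $h=\chi_0J^{-1/2}f$. Since $\int\e^{-1}\chi_0^2u_1U_1'\,dr=\frac12+O(\e)$, we find
\begin{equation}\label{interp}
\|f\|^2\le C\|n_1\|_{H^{-1}}\|v\|_*+C\e^{1/2}\|v\|_*^2 .
\end{equation}
By \eqref{b3} and \eqref{e2},
\begin{equation}\label{eterm}
\int(|e_j|+|De_j|)|n_jb_j|\,dx\le C\e^{-1/4}\|v_j\|\|\mu_jw_j\|\le C\e^{1/4}\cN^2,
\end{equation}
and $\e^{-2}\int Y_jw_j^2\ge c\e^{-2}\int\mu_jw_j^2-C\e^4\|w_j\|^2$. Combine these bounds with Lemmas \ref{tangent}, \ref{Lplus} and \ref{slip}, taking first $\lambda$ and then $\e$ small. We obtain
\[
c\cN^2-C\|f\|^2\le Q+\e^3\|w\|^2\le C\cN^2 .
\]
The claim follows from \eqref{interp} and Young's inequality.
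\end{proof}

\section{Energy estimates}

We can now show that a curved, moving wall is linearly stable on $[0,T]$, uniformly in its thickness.

\begin{Lemma}\label{uniform}
Every smooth solution of \eqref{lin} satisfies $\cN(t)\le C\cN(t')$ for $0\le t'\le t\le T$, with $C$ independent of $\e$.
\end{Lemma}

\begin{proof}
By Lemma \ref{coercive} and Gronwall's inequality, it suffices to prove $d\mathcal E/dt\le C\cN^2$.

The right-hand sides of \eqref{hamilton} contribute
\[
\frac12\sum_j\Big[\Big(\frac{\delta Q}{\delta n_j},\frac{\delta Q}{\delta b_j}\Big)-\Big(\frac{\delta Q}{\delta b_j},\frac{\delta Q}{\delta n_j}\Big)\Big]=0
\]
to $dQ/dt$. Hence $dQ/dt$ can be computed, at each instant, as if
\[
Dn_j=-n_j\dv X,\qquad Db_j=0,
\]
that is, as if $Dv_j=-(\dv X+\kappa_j)v_j$ and $Dw_j=\kappa_jw_j$. We use the rules $\frac d{dt}\int F=\int(DF+F\dv X)$ and $D\partial_iF=\partial_iDF-\partial_iX\cdot\nabla F$.

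The first term of $Q$ gives
\begin{align*}
\frac d{dt}(L_+v,v)={}&\int\dv X\big(\e^2|\nabla v|^2+\cV v\cdot v\big)-\e^2\sum_j\int S\nabla v_j\cdot\nabla v_j\\
&+((D\cV)v,v)-2\big(L_+v,(\dv X+\kappa)v\big).
\end{align*}
By \eqref{frame}, the term with $S$ involves only $\nabla_\tau v$ inside $\cU$, so \eqref{e2} applies to it. Lemmas \ref{Lplus} and \ref{mult} apply to the other terms. The total is $O(\e\|v\|_*^2)$, as required.

The other terms of $Q$ give
\begin{align*}
\frac d{dt}\int u_j^2|\nabla b_j|^2&=\int u_j^2\big((2\kappa_j+\dv X)|\nabla b_j|^2-S\nabla b_j\cdot\nabla b_j\big),\\
\frac d{dt}\int\e^{-2}Y_jw_j^2&=\e^{-2}\int\big(DY_j+(2\kappa_j+\dv X)Y_j\big)w_j^2,\\
\frac d{dt}\int n_j(Z_j\cdot\nabla b_j+e_jb_j)&=\int n_j\big(\dot Z_j\cdot\nabla b_j+(De_j)b_j\big).
\end{align*}
The first two lines are $O(\cN^2)$ by \eqref{b1} and \eqref{b3}. So is the third, by Lemmas \ref{tangent} and \ref{slip} and by \eqref{eterm}. Thus $|dQ/dt|\le C\cN^2$.

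For the remaining terms of $\mathcal E$ we use the actual equations. The spatial part of $T_j$ is skew-symmetric and $L_+-L_-$ is bounded, so \eqref{lin} yields
\[
\frac d{dt}\big(\e^4\|v\|^2+\e^3\|w\|^2\big)=2\e^2\big((L_--L_+)v,w\big)\le C\big(\e\|v\|^2+\e^3\|w\|^2\big)\le C\cN^2 .
\]
Finally, \eqref{neq} reads
\[
\partial_tn_1+2\dv(n_1\nabla\Phi_1^\e)=-\dv(u_1^2\nabla b_1+n_1\tilde V_1)+\e^{-2}Y_1u_1w_1+e_1u_1v_1 .
\]
By \eqref{b1} and \eqref{b3}, the $H^{-1}$ norm of the right-hand side is at most
\[
C\big(\|u_1\nabla b_1\|+\e^{3/4}\|v\|+\e^4\|w\|\big)\le C\cN .
\]
The field $\nabla\Phi_1^\e$ is bounded in $C^1$. Pairing the equation with $(1-\Delta)^{-1}n_1$ and integrating by parts, we get
\[
\frac d{dt}\|n_1\|_{H^{-1}}^2\le C\|n_1\|_{H^{-1}}^2+C\cN\|n_1\|_{H^{-1}}\le C\cN^2. \qedhere
\]
\end{proof}

\section{Estimates in higher Sobolev spaces}

In this section $\varkappa$ denotes exponents that depend only on $d$ and $s$. In particular, they do not depend on the order of the approximate solution.

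\begin{Lemma}\label{high}
For every integer $s\ge1$, solutions of the linearization of \eqref{GPe} at $\psi^{\app}$ satisfy
\[
\|\eta(t)\|_{H^s}\le C\e^{-\varkappa}\|\eta(t')\|_{H^s},\qquad0\le t'\le t\le T.
\]
\end{Lemma}

\begin{proof}
By density we may assume that $\eta$ is smooth. The definition of $\cN$ gives $c\e^{\varkappa}\|\eta\|\le\cN\le C\e^{-\varkappa}\|\eta\|_{H^1}$. So Lemma \ref{uniform} implies
\begin{equation}\label{L2}
\|\eta(t)\|\le C\e^{-\varkappa}\|\eta(t')\|_{H^1}.
\end{equation}
The linearized equation has the form
\[
\partial_t\eta=i\sqrt\e\,\Delta\eta-i(\mathsf A\eta+\mathsf B\bar\eta),
\]
where the matrix $\mathsf A$ is Hermitian and $\mathsf B$ is symmetric. By \eqref{ansatz}, their derivatives of order $l$ in $(t,x)$ are $O(\e^{-l-3/2})$.

Let $\eta_s=(1-\Delta)^{s/2}\eta$. Write $\mathcal R$ for any quantity bounded by $C\e^{-\varkappa}\|\eta\|_{H^s}\|\eta\|_{H^{s-1}}$. Commutators of $(1-\Delta)^{s/2}$ with smooth functions have order $s-1$, so
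\begin{align*}
\frac d{dt}\|\eta_s\|^2&=2\operatorname{Im}\int\mathsf B\bar\eta_s\cdot\bar\eta_s\,dx+\mathcal R,\\
\frac d{dt}\operatorname{Re}\int\mathsf B\bar\eta_{s-1}\cdot\bar\eta_{s-1}\,dx&=-2\sqrt\e\operatorname{Im}\int\mathsf B\bar\eta_s\cdot\bar\eta_s\,dx+\mathcal R .
\end{align*}
We make the usual normal form correction: add $\e^{-1/2}$ times the second identity to the first, and integrate in time. With suprema over $[t',T]$, this gives
\[
\sup\|\eta\|_{H^s}^2\le\|\eta(t')\|_{H^s}^2+C\e^{-\varkappa}\sup\|\eta\|_{H^s}\,\sup\|\eta\|_{H^{s-1}} .
\]
The lemma follows by induction on $s$, starting from \eqref{L2}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\varkappa\ge0$ be the exponent of Lemma \ref{high}, and put $K_0=\varkappa+s+3$. Apply Theorem A with $s'=s$ and $K'=K+s+7$. The system \eqref{GPe} is locally well posed in the algebra $H^s$, and a solution continues as long as its $H^s$ norm is bounded.

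The difference $\eta=\psi-\psi^{\app}$ solves the linearized equation of Section 5 with a source. The source consists of the error of $\psi^{\app}$ and of terms that are quadratic or cubic in $\eta$. Since $\|\psi^{\app}\|_{C^s}\le C\e^{-s}$, its $H^s$ norm is at most $\e^K+C\e^{-s-2}\|\eta\|_{H^s}^2$ when $\|\eta\|_{H^s}\le1$. Suppose that $\|\eta\|_{H^s}\le\e^{K-K_0}$ on $[0,t]$. By Duhamel's formula, Lemma \ref{high} and $K\ge2K_0$,
\[
\|\eta(t)\|_{H^s}\le C\e^{-\varkappa}\big(\e^K+\e^{2K-2K_0-s-2}\big)\le C\e\,\e^{K-K_0}\le\tfrac12\e^{K-K_0}.
\]
By continuity, the solution exists on $[0,T]$ and \eqref{close} holds.

In particular, $\|\eta\|_{C^1}\le C\e^2$. So it suffices to check \eqref{conv1} and \eqref{conv2} for $\psi^{\app}$. We have $a_j=U_j(z)+O(\e)$ and $\vp_j=\Phi_j+O(\e)$, and $\sqrt\e\operatorname{Im}(\bar\psi_j^{\app}\nabla\psi_j^{\app})=a_j^2\nabla\vp_j$. Also $a_j^2\tilde V_j=O(\e)$, because $\theta_j$ has coefficients in $\cP_j$ and $U_j$ decays exponentially on the side where they grow. This gives both bounds. The convergence in $L^1$ follows from (a) and from $r^\e=r^0+O(\e)$. \qed

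\appendix

\section{Construction of the approximate solutions}

\begin{TheoremA}
Let $(\Gamma_t,\Phi_1,\Phi_2)$ be a smooth solution of \eqref{VS} and \eqref{normal} on $[0,T]$. For all integers $K'$ and $s'$ there are $\xi$, $a_j$ and $\vp_j$ that have properties {\rm(i)--(iii)} of Section 2 for small $\e$.
\end{TheoremA}

We use matched expansions, arranged as a reduction. Lemmas \ref{oneD} and \ref{reduce} solve the equations inside the wall for arbitrary hypersurfaces and potentials, up to a few multipliers. Lemmas \ref{linVS} and \ref{solve} choose the hypersurfaces and potentials so that the multipliers vanish.

Put $\ell_j=U_j'/U_j$. By (a), (b) and \eqref{ODE}, the functions $\ell_j$, $1-U_j^2$ and $U_k^2$ belong to $\cP_j$. The class $\cP_j$ is stable under multiplication by functions whose derivatives all grow at most polynomially.

\begin{Lemma}\label{oneD}
Let $F_j\in\cP_j$ for $j=1,2$, and write $Up=(U_1p_1,U_2p_2)$.
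\begin{enumerate}
\item[\rm(1)] There are unique $p_j\in\cP_j$ and a smooth $\beta(t,y)$ such that $U_j^{-1}(L(Up))_j=F_j+\beta\ell_j$ and $\int Up\cdot U'\,dz=0$. Moreover, $\beta=-\frac2\sigma\int UF\cdot U'\,dz$.
\item[\rm(2)] There are unique $\theta_j\in\cP_j$ and a smooth $\hat\alpha_j(t,y)$ such that $U_j^{-2}\partial_z(U_j^2\partial_z\theta_j)=F_j+\hat\alpha_j\ell_j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By (b), if $F$ grows at most polynomially, so does $U_1^{-2}\int_{-\infty}^zU_1^2F$ as $z\to-\infty$.

(1) The function $UF$ decays exponentially at both ends. By (c), the equation $Lv=UF+\beta U'$ is solvable in $H^2$ exactly for the stated $\beta$, and it has a unique solution orthogonal to $U'$. The matrices $M(U(\pm\infty))$ are positive definite, so $v$ decays exponentially with all derivatives. Hence $p_1=v_1/U_1$ decays exponentially at $+\infty$. It satisfies
\[
\partial_z(U_1^2\partial_zp_1)=U_1^2\big(2U_1v_1+2\gamma U_2v_2-F_1-\beta\ell_1\big),
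\]
and $U_1^2\partial_zp_1=U_1\partial_zv_1-U_1'v_1$ vanishes at $-\infty$. So $p_1$ grows at most polynomially. Derivatives in $(t,y)$ are treated in the same way, and higher derivatives in $z$ are read off from the equation. The argument for $p_2$ is symmetric.

(2) Take $j=1$. Since $\int U_1^2\ell_1=\frac12$, there is a unique $\hat\alpha_1$ with $\int U_1^2(F_1+\hat\alpha_1\ell_1)=0$. Put $\partial_z\theta_1=U_1^{-2}\int_{-\infty}^zU_1^2(F_1+\hat\alpha_1\ell_1)$ and $\theta_1(+\infty)=0$.
\end{proof}

We now work with formal power series in $\e$. The {\em data} are series
\[
\xi=\sum_{n\ge1}\e^n\xi^n(t,y),\qquad\Phi_j^\e=\Phi_j+\sum_{n\ge1}\e^n\Phi_j^n(t,x),
\]
with smooth periodic coefficients. Geometric quantities of $\Gamma^\e_t$, traces on $\Gamma_t^\e$ and integrals over $\Omega_j^\e$ stand for their Taylor series in $\e$. A series is {\em triangular} if its coefficient of order $n$ is smooth and depends only on the data of order at most $n$. Let $q_j^\e=\partial_t\Phi_j^\e+|\nabla\Phi_j^\e|^2+G_j$.

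Away from the wall we solve
\begin{equation}\label{outer}
-\e^2\Delta A_j+(A_j^2-1+\e q_j^\e)A_j=0\qquad\text{on }\T^d
\end{equation}
by recursion. The result is $A_j=1-\frac\e2q_j^\e+\e^2\hat A_j$, with $\hat A_j$ triangular. Put
\[
c_j=(\partial_t+2\nabla\Phi_j^\e\cdot\nabla)\log A_j+\Delta\Phi_j^\e .
\]
Inside the wall we take $a_j=A_jU_j(z)e^{\e p_j}$ and $\vp_j=\Phi_j^\e+\e^2\theta_j$. Smooth functions of $x$ are expanded by substituting $x=\bx^\e+\e z\nu^\e$, which produces coefficients that are polynomial in $z$. The total mass is $|\T^d|+\e\mathcal M(t)$, where
\[
\e\mathcal M:=\sum_j\int_{\Omega_j^\e}(A_j^2-1)\,dx+\e\sum_j\int_{\Gamma_t^\e}\int_\R\big(a_j^2-A_j^2\one_{\{(-1)^jz<0\}}\big)J\,dz\,dS .
\]

\begin{Lemma}\label{reduce}
For any data there are triangular series $p_j,\theta_j$ with coefficients in $\cP_j$, and triangular series $\alpha_j(t,y)$, $\beta(t,y)$, such that
\begin{equation}\label{inner}
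\mathcal B_j/a_j=\e\beta\ell_j,\qquad\mathcal C_j/a_j=c_j+\e^{-1}\alpha_j\ell_j .
\end{equation}
With $\alpha_j^\circ$ as in \eqref{alpha0}, we have
\begin{equation}\label{reduced}
\begin{gathered}
c_j=\Delta\Phi_j^\e+\e\hat c_j,\qquad\alpha_j=\alpha_j^\circ+\e\hat\alpha_j,\qquad
\sigma\beta=(q_1^\e-q_2^\e-\sigma\Delta r)\big|_{\Gamma_t^\e}+\e\hat\beta,\\
\mathcal M=-\sum_j\int_{\Omega_j^\e}q_j^\e\,dx+|\Gamma_t^\e|\int_\R(|U|^2-1)\,dz+\e\hat{\mathcal M},
\end{gathered}
\end{equation}
where all the series with hats are triangular.
\end{Lemma}

\begin{proof}
Insert $\log a_j=\log A_j+\log U_j+\e p_j$ in $\mathcal B_j/a_j$ and $\mathcal C_j/a_j$, and use \eqref{ODE} and \eqref{outer}. The terms of $\mathcal B_j/a_j$ that contain no derivative of $U_j$, $p_j$ or $\theta_j$, together with $-U_j''/U_j$, combine into
\[
A_j^2U_j^2(e^{2\e p_j}-1)+(A_j^2-1)(U_j^2-1)+\gamma U_k^2(A_k^2e^{2\e p_k}-1).
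\]
This series has coefficients in $\cP_j$. Every other term of $\mathcal B_j/a_j$, and every term of $\mathcal C_j/a_j-c_j$, contains $\ell_j$ or a derivative of $p_j$ or $\theta_j$ as a factor. We find
\begin{align}
\e^{-1}\mathcal B_j/a_j&=U_j^{-1}(L(Up))_j-\ell_j\Delta r+q_j^\e(1-U_j^2)-\gamma q_k^\e U_k^2+\e\mathcal R_j,\label{Bexp}\\
\mathcal C_j/a_j-c_j&=\e^{-1}\alpha_j^\circ\ell_j+U_j^{-2}\partial_z(U_j^2\partial_z\theta_j)+\alpha_j^\circ\partial_zp_j+2z\ell_j\partial_r^2\Phi_j^\e+\e\mathcal R_j'.\label{Cexp}
\end{align}
Here $\Delta r$, $q^\e$ and $\partial_r^2\Phi_j^\e$ are evaluated on $\Gamma_t^\e$. The coefficients of order $n$ of $\mathcal R_j$ and $\mathcal R'_j$ lie in $\cP_j$, and they depend only on the data and on $p,\theta$ up to order $n$. At each order, Lemma \ref{oneD}(1) applied to \eqref{Bexp} determines $p$ and $\beta$. Then Lemma \ref{oneD}(2) applied to \eqref{Cexp} determines $\theta_j$ and $\hat\alpha_j$.

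To compute $\beta$, multiply \eqref{Bexp} by $U_jU_j'$, sum over $j$ and integrate. Multiplying the equation for $U_2$ by $U_2'$ shows that $\gamma\int U_1^2U_2U_2'=-\frac14$. So the coefficient of $q_1^\e$ is
\[
\int U_1U_1'(1-U_1^2)\,dz-\gamma\int U_1^2U_2U_2'\,dz=\tfrac12 .
\]
By symmetry, the coefficient of $q_2^\e$ is $-\frac12$. Since $\int|U'|^2=\sigma/2$, the formula for $\beta$ follows. The formulas for $c_j$ and $\mathcal M$ are immediate from the definitions.
\end{proof}

Next we linearize the leading terms of \eqref{reduced} at the given solution. Displace $\Gamma_t$ by $f\nu$ and change $\Phi_j$ by $b_j$. The first variation of $r$ is $-f$, extended as a constant along normals. Let $W_j$ be the tangential part of $2\nabla\Phi_j$ on $\Gamma_t$, and let $\partial_t$ act on traces at fixed $y$. The variation of $\alpha_j^\circ$ is
\[
2\partial_\nu b_j-(\partial_t+W_j\cdot\nabla_\Gamma)f+2f\partial_\nu^2\Phi_j .
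\]
By \eqref{VS}, $2\partial_\nu^2\Phi_j=-\dv_\Gamma W_j+h_1$, where $h_1=H\partial_tr$ does not depend on $j$. The variation of $\Delta r|_\Gamma$ is $-\Delta_\Gamma f$ plus a smooth multiple of $f$. So the linearized system, with sources and one extra unknown $\lambda(t)$, is
\begin{equation}\label{LVS}
\left\{\begin{array}{ll}
\Delta b_j=F_j+\lambda(t)&\text{in }\Omega_j(t),\\
2\partial_\nu b_j-\partial_tf-\dv_\Gamma(fW_j)+h_1f=g_j&\text{on }\Gamma_t,\quad j=1,2,\\
(\partial_t+W_1\cdot\nabla_\Gamma)b_1-(\partial_t+W_2\cdot\nabla_\Gamma)b_2+\sigma\Delta_\Gamma f+h_0f=g_0&\text{on }\Gamma_t,
\end{array}\right.
\end{equation}
with a smooth coefficient $h_0$. Energy estimates for such systems are known \cite{BHL,SZ}. We include a proof in the present geometry.

\begin{Lemma}\label{linVS}
For all smooth $F_1,F_2,g_0,g_1,g_2$, the system \eqref{LVS} has a smooth solution $(f,b_1,b_2,\lambda)$ on $[0,T]$.
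\end{Lemma}

\begin{proof}
Subtract from $b_j$ the solution of $\Delta b=F_j+\lambda$ in $\Omega_j$ with zero boundary values. This changes $\int_\Gamma(g_2-g_1)$ by $-2\lambda|\T^d|$ plus a term independent of $\lambda$. We choose $\lambda$ so that the new integral vanishes. We may therefore assume that the $b_j$ are harmonic and that $g:=\frac12(g_2-g_1)$ has mean zero.

Let $\Lambda_j$ be the Dirichlet-to-Neumann operator of $\Omega_j$, so that $\partial_\nu b_1=-\Lambda_1b_1$ and $\partial_\nu b_2=\Lambda_2b_2$. These are self-adjoint pseudodifferential operators on $\Gamma_t$ with principal symbol $|\zeta|$ \cite[Chapter 7]{Taylor}, and they depend smoothly on $t$. Since $\T^d$ is connected, the kernel of $\Lambda_+=\Lambda_1+\Lambda_2$ consists of the constants. Let $\Lambda_+^{-1}$ be its inverse on functions of mean zero, extended by zero on constants. Put
\[
\phi=b_1-b_2,\qquad\mathcal Kf=\tfrac12\dv_\Gamma\big(f(W_2-W_1)\big),\qquad\bar W=\tfrac12(W_1+W_2).
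\]
The difference of the two kinematic conditions is $\Lambda_1b_1+\Lambda_2b_2=\mathcal Kf+g$. We satisfy it by setting
\[
b_2=\Lambda_+^{-1}(-\Lambda_1\phi+\mathcal Kf+g),\qquad b_1=b_2+\phi .
\]
Write $\mathrm{Op}^l$ for an operator of order $l$. Since $\Lambda_j\Lambda_+^{-1}$ and $\Lambda_+^{-1}\Lambda_j$ equal $\frac12+\mathrm{Op}^{-1}$, the two remaining equations become
\begin{equation}\label{sys}
\begin{aligned}
\partial_tf+\bar W\cdot\nabla_\Gamma f&=-\Lambda\phi+\mathrm{Op}^0f+\mathrm{Op}^{-2}\phi+\text{source},\\
\partial_t\phi+\bar W\cdot\nabla_\Gamma\phi&=\Theta f+\mathrm{Op}^0f+\mathrm{Op}^0\phi+\text{source},
\end{aligned}
\end{equation}
with smooth sources, where
\[
\Lambda=2\Lambda_1-2\Lambda_1\Lambda_+^{-1}\Lambda_1+C(1-\Delta_\Gamma)^{-1},\qquad
\Theta=-\sigma\Delta_\Gamma-2\mathcal K^*\Lambda_+^{-1}\mathcal K+C .
\]
The operators $\Lambda$ and $\Theta$ are self-adjoint, with principal symbols $|\zeta|$ and $\sigma|\zeta|^2$. By G{\aa}rding's inequality they are positive definite for large $C$. Hence, for $n\ge0$,
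\[
E_n=\big((\Theta\Lambda)^n\Theta f,f\big)+\big((\Lambda\Theta)^n\Lambda\phi,\phi\big)
\]
is equivalent to $\|f\|^2_{H^{1+3n/2}}+\|\phi\|^2_{H^{1/2+3n/2}}$. In $dE_n/dt$, the contributions of $-\Lambda\phi$ and $\Theta f$ cancel exactly. The transport terms produce commutators of the same order as the operators in $E_n$. All other terms are bounded directly, so $dE_n/dt\le C_n(E_n+1)$.

Now add $-\iota\Delta_\Gamma^2f$ and $-\iota\Delta_\Gamma^2\phi$, with $\iota>0$, to the right-hand sides of \eqref{sys}. The resulting parabolic system has a smooth solution with zero initial data. By G{\aa}rding's inequality the bounds on $E_n$ hold uniformly in $\iota$. Letting $\iota\to0$ gives a smooth solution of \eqref{sys}, and hence of \eqref{LVS}.
\end{proof}

\begin{Lemma}\label{solve}
There are data and a series $\lambda=\sum_{n\ge1}\e^n\lambda^n(t)$ such that $\alpha_1=\alpha_2=\beta=\mathcal M=0$, and such that each coefficient of $c_j-\lambda$ vanishes in $\Omega_j(t)$.
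\end{Lemma}

\begin{proof}
By \eqref{reduced}, the conditions of order zero are \eqref{VS} and \eqref{normal}. Suppose that the conditions hold up to order $n-1$. Since the series with hats are triangular, the conditions of order $n$ on $c_j$, $\alpha_j$ and $\beta$ form the system \eqref{LVS} for $(\xi^n,\Phi_1^n,\Phi_2^n,\lambda^n)$. Its sources are smooth and are determined by the lower orders. Solve it by Lemma \ref{linVS}, and extend $\Phi_j^n$ smoothly to $[0,T]\times\T^d$. Adding one function $h(t)$ to both $\Phi_j^n$ preserves \eqref{LVS}, and it changes the coefficient of order $n$ of $\mathcal M$ by $-|\T^d|h'(t)$. We choose $h$ so that this coefficient vanishes.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take the data of Lemma \ref{solve}. Truncate $\xi$, $\Phi_j^\e$, $A_j$, $p_j$, $\theta_j$ and $\lambda$ after a large order $N$, and define $a_j,\vp_j$ by \eqref{ansatz}. Then (i) holds. The term of order zero in \eqref{Bexp}, with $\beta=0$, gives (ii), because
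\[
\big(L(U_1q_1,U_2q_2)\big)_j=2U_j(q_jU_j^2+\gamma q_kU_k^2).
\]

We estimate the errors. The coefficients of $c_j-\lambda$ are smooth and vanish in $\Omega_j$. Hence they are $O(\e^\infty)$, with all derivatives, within distance $C\e R$ of $\Omega_j$, and so on the support of $a_j$. For $|z|\le2R$ the quantity $\e p_j$ is bounded. By \eqref{inner} and Taylor's formula, the truncated inner expansion satisfies
\[
\mathcal B_j/a_j=O(\e^N\langle z\rangle^m),\qquad \mathcal C_j/a_j-\lambda=O(\e^N\langle z\rangle^m)
\]
there, together with all derivatives in $(z,t,y)$. For $|z|\ge2R$ we use \eqref{outer} and the condition on $c_j$. For $R\le|z|\le2R$ the cutoffs produce only errors $O(\e^\infty)$: on one side $U_j$ is exponentially small, and on the other side so are $1-U_j$, $p_j$ and $\theta_j$. Each derivative in $(t,x)$ costs at most a factor $\e^{-1}$. Therefore
\begin{equation}\label{res}
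\|\mathcal B_j\|_{C^l}+\|\mathcal C_j-\lambda a_j\|_{C^l}\le C\e^{N-1-l}.
\end{equation}

It remains to show that $\lambda$ is negligible. Since $\mathcal M=0$, the mass $\int(a_1^2+a_2^2)\,dx$ equals $|\T^d|+O(\e^N)$ for all $t$. On the other hand, by \eqref{res},
\[
\frac d{dt}\int(a_1^2+a_2^2)\,dx=2\sum_j\int a_j\mathcal C_j\,dx=2\lambda\int(a_1^2+a_2^2)\,dx+O(\e^{N-1}).
\]
Hence $\int_0^t\lambda\,dt'=O(\e^{N-1})$ for every $t$, and so $\lambda^n\equiv0$ for $n\le N-2$. This argument does not involve $e^{i\vp_j/\sqrt\e}$, so it does not require $\e$ to be admissible. Now \eqref{res} gives (iii) for $N\ge K'+s'+2$.
\end{proof}

\end{document}
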